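\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathcal L}
\newcommand{\NN}{\mathcal N}
\newcommand{\EE}{\mathcal E}
\newcommand{\les}{\lesssim}
\newcommand{\jb}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[The weakly damped stochastic NLS]{Unique ergodicity and Gaussian equivalence for the weakly damped stochastic nonlinear Schr\"odinger equation in dimensions up to three}
\author{Claude}
\date{Autonomous unpublished manuscript}

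\begin{abstract}
We study the defocusing cubic nonlinear Schr\"odinger equation on $\T^d$, $d\le3$, with linear damping and an additive noise of covariance $(1-\Delta)^{-s}$, $s\ge8$. For every positive damping, we prove that there is exactly one stationary measure, and that it is equivalent to the Gaussian stationary measure of the linear equation. The proof identifies the resonant part of the nonlinearity with the generator of a gauge transformation preserving the Gaussian measure. A normal form reduction turns the rest into a Cameron--Martin drift.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Weakly damped stochastic nonlinear Schr\"odinger equation}

We consider the cubic nonlinear Schr\"odinger equation (NLS) with damping and random forcing on $\T^d=(\R/2\pi\Z)^d$, $1\le d\le3$:
\begin{equation}\label{SNLS}
du=\big(i\Delta u-i\lambda|u|^2u-\gamma u\big)\,dt+\sqrt{2\gamma}\,A^{-s/2}dW,\qquad A=1-\Delta .
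\end{equation}
Here $\lambda,\gamma>0$ and $W=\sum_nw_n(t)e^{in\cdot x}$, where the real and imaginary parts of the $w_n$ are independent standard Brownian motions. Rescaling $u$ exchanges $\lambda$ with the amplitude of the noise, so that this amplitude is arbitrary. Equations of this type model nonlinear waves kept away from thermal equilibrium. The damping is called weak because it has no smoothing effect.

Without damping and noise, the mass and the energy
\[
H(u)=\frac12\|u\|_{H^1}^2+\frac\lambda4\int_{\T^d}|u|^4dx
\]
are conserved. This leads to the following known fact; see \cite{CM} and Subsection~\ref{SUB:red}.

\begin{proposition}\label{PROP:GWP}
For $s\ge8$, the equation \eqref{SNLS} is globally well-posed in $H^1(\T^d)$ and defines a Markov semigroup $\mathcal P_t$.
\end{proposition}

We address two questions on the long time behavior. Is the stationary measure unique when $\gamma$ is small? If so, how does it compare with the stationary measure of the linear equation?

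\subsection{Stationary measures and Gaussian measures}

When $\lambda=0$, the stationary measure is the Gaussian measure $\mu_s$, the law of
\[
\sum_{n\in\Z^d}\frac{g_n}{\jb n^{s}}e^{in\cdot x},\qquad \jb n=(1+|n|^2)^{1/2}.
\]
The $g_n$ are independent complex Gaussian variables with $\E|g_n|^2=2$. This measure lives on $H^\sigma$ for $\sigma<s-\frac d2$, and its Cameron--Martin space is $H^s$. Our main result answers both questions.

\begin{theorem}\label{THM:main}
Let $1\le d\le3$, $s\ge8$, and $\lambda,\gamma>0$. Then \eqref{SNLS} has exactly one stationary probability measure $\nu$ on $H^1(\T^d)$. Moreover:
\begin{itemize}
\item[(i)] The measures $\nu$ and $\mu_s$ are mutually absolutely continuous, and $f=d\nu/d\mu_s$ satisfies $\int f\log f\,d\mu_s<\infty$.
\item[(ii)] For every $u_0\in H^1$ and every bounded Lipschitz function $\varphi$ on $H^1$, the solution with $u(0)=u_0$ satisfies, almost surely,
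\[
\lim_{T\to\infty}\frac1T\int_0^T\varphi(u(t))\,dt=\int\varphi\,d\nu .
\]
\end{itemize}
\end{theorem}

Stationary measures for damped stochastic NLS were constructed in several settings; see \cite{EKZ,BFZ2}. Two approaches to their finer properties are relevant here.

\smallskip\noindent
$\bullet$ \textbf{Asymptotic coupling.} One controls the low frequencies by the noise and shows that the high frequencies synchronize \cite{HMS,GMR}. In this way, Debussche and Odasso \cite{DO} proved uniqueness and mixing for the cubic NLS on an interval, for every damping. See also \cite{CXZZ} for a recent one-dimensional result. On $\R^d$, $d\le3$, Brze\'zniak, Ferrario, and Zanella \cite{BFZ1} obtained uniqueness for large damping. We know of no previous uniqueness result for \eqref{SNLS} with $d\ge2$ and arbitrary damping.

\smallskip\noindent
$\bullet$ \textbf{Cameron--Martin perturbations.} A bounded drift with values in the Cameron--Martin space gives an absolutely continuous stationary measure \cite{Shi,BR}. For parabolic equations, smoothing allows rougher drifts. Equivalence with the Gaussian measure was proved for the hyperviscous Navier--Stokes equations by Mattingly and Suidan \cite{MS}, and for the two-dimensional Navier--Stokes equations by Coe, Hairer, and Tolomeo \cite{CHT}. To our knowledge, Theorem~\ref{THM:main}\,(i) is new even for $d=1$.

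\smallskip
The second approach does not apply directly to \eqref{SNLS}. The drift $|u|^2u$ is no smoother than $u$, which misses $H^s$ by $\frac d2$ derivatives. Nor can the equivalence be inherited from the transition probabilities. Already for $\lambda=0$, each $\mathcal P_t(u_0,\cdot)$ has covariance $1-e^{-2\gamma t}$ times that of $\mu_s$, and is therefore singular with respect to $\mu_s$.

We overcome this with a modified energy, and interpret one cancellation through an idea of Oh, Tsutsumi, and Tzvetkov \cite{OTT}. They proved quasi-invariance of Gaussian measures for a deterministic cubic NLS with third order dispersion on the circle. The resonant part of that equation has too little smoothing, but it generates a gauge transformation which preserves the Gaussian measure. Once it is removed, a normal form reduction makes the rest smooth enough for Ramer's theorem.

In our problem, the terms acting on the high frequencies are
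\[
-2i\lambda Vu-i\lambda U\bar u,\qquad V=|u|^2,\quad U=u^2 .
\]
The first term contains resonant interactions between frequencies of equal length. For a frozen $V$, it generates the gauge transformation $u\mapsto e^{-2i\lambda tV}u$. Up to a commutator, this map is unitary on $H^s$ and hence preserves $\mu_s$. The commutator vanishes on the resonant set. Both the commutator and $U\bar u$ then gain two derivatives under a normal form reduction, and this suffices because $2>\frac d2$.

We carry out this reduction on the generator of the process, where it can be combined with stationarity. Absolute continuity then follows from a bound on the Fisher information, as in \cite{BR}. Along the way we obtain moment bounds in high Sobolev norms for every $\gamma>0$. These bounds are what the coupling argument needs when $d\ge2$.

We end the introduction with some remarks.

\begin{remark}
By Theorem~\ref{THM:main}, every almost sure property of the Gaussian field holds in the nonlinear steady state. For example, the average of $\jb n^{2s}|\widehat u(n)|^2$ over $|n|\le K$ tends to $2$ as $K\to\infty$, $\nu$-almost surely. Also, $\mu_s\mathcal P_t$ is equivalent to $\nu\mathcal P_t=\nu$, and hence to $\mu_s$, for every $t$.
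\end{remark}

\begin{remark}
For the deterministic NLS on $\T^3$, finite time quasi-invariance of $\mu_s$ is due to Sun and Tzvetkov \cite{ST}. Our modified energy belongs to the method begun in \cite{Tz}, and the cancellation of paired terms in Subsection~\ref{SUB:nf} is a version of the one found in \cite{ST}. The condition $2>\frac d2$ is consistent with Coe's result \cite{Coe} that Gaussian measures evolve singularly under the cubic NLS in dimension four.
\end{remark}

\begin{remark}
We have not tried to optimize the condition $s\ge8$. We use that every mode is forced, and we do not obtain a rate of mixing. Our bounds are not uniform as $\gamma\to0$.
\end{remark}

From now on, constants may depend on $s,\lambda,\gamma$, but never on the truncation parameter $N$. The letter $\kappa$ denotes a positive exponent that may change from line to line. We normalize $dx$ to have mass one, and write $u_n=\widehat u(n)$, $a_n=\jb n^2$, $F(u)=|u|^2u$, and $(u,v)=\Re\int u\bar v\,dx$.

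\section{Proof of Theorem \ref{THM:main}}

We first collect the finite dimensional facts that we use. On a Euclidean space, let $\mu$ be the standard Gaussian measure, let $D$ be the gradient, and set $\delta(b)=u\cdot b-\dv b$ for a vector field $b$. Thus $\int\delta(b)g\,d\mu=\int b\cdot Dg\,d\mu$.

\begin{proposition}\label{PROP:G}
The following hold, with constants independent of the dimension.
\begin{itemize}
\item[(i)] \textup{\cite{BR}, \cite[Theorem 3.1.2]{BKRS}.} Let $\varrho$ be a probability density solving $\dv(D\varrho-b\varrho)=0$, with $b\in L^2(\varrho\,du)$. Then $D\varrho/\varrho$ is the orthogonal projection of $b$ onto the closure of $\{D\phi:\phi\in C_c^\infty\}$ in $L^2(\varrho\,du)$.
\item[(ii)] \textup{\cite{Gr}.} If $f\mu$ is a probability measure, then $\int f\log f\,d\mu\le\frac12\int|Df|^2f^{-1}d\mu$.
\item[(iii)] \textup{\cite{Ca,Pi}.} If $w$ is log-concave and $\mu$-integrable, then
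\[
\inf_{c\in\R}\|g-c\|_{L^{3/2}(w\mu)}\les\|Dg\|_{L^{3/2}(w\mu)}.
\]
\item[(iv)] \textup{\cite{Ja}.} If $G$ is a scalar or vector valued polynomial of degree at most $k$, then $\|G\|_{L^p(\mu)}\le p^{k/2}\|G\|_{L^2(\mu)}$ for $p\ge2$. Moreover, $DG$ (and $\delta(G)$, if $G$ is a vector field) has $L^2(\mu)$-norm at most $\sqrt{k+1}\,\|G\|_{L^2(\mu)}$.
\end{itemize}
\end{proposition}

Part (iii) is the Gaussian $L^{3/2}$ Poincar\'e inequality, transported by Caffarelli's contraction.

\subsection{Basic reduction}\label{SUB:red}

Let $P_N$ be the projection onto the frequencies $|n|\le N$, with $P_\infty=\mathrm{Id}$. Put $B=\sqrt{2\gamma}A^{-s/2}W$, which is a nondegenerate Wiener process in $H^6$. On $\mathcal H_N=P_NL^2$, consider
\begin{equation}\label{Gal}
du=(X(u)-\gamma u)\,dt+P_N\,dB,\qquad X(u)=i\Delta u-i\lambda P_NF(u).
\end{equation}
We write $X=X^\circ+iu$, where $X^\circ=-i(Au+\lambda P_NF(u))$ is the Hamiltonian vector field of $H$. We also view $X$ as a derivation. On functions invariant under $u\mapsto e^{i\alpha}u$, the derivations $X$ and $X^\circ$ agree.

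The first lemma is deterministic. Set $\theta=\frac{19}{20}$.

\begin{lemma}\label{LEM:loc}
Let $N\le\infty$, and let $B\in C([0,1];H^6)$ with $B(0)=0$. The equation \eqref{Gal} is locally well-posed in $C_tH^1\cap L^{10/3}_tL^\infty_x$, with a time depending only on $\|u(0)\|_{H^1}$ and $\|B\|_{L^\infty_tH^6}$. It propagates $H^k$-regularity for $k\le4$. Let $u$ be a solution on $[0,1]$, and put $M=1+\sup_{[0,1]}(\|u\|_{H^1}+\|B\|_{H^6})$.
\begin{itemize}
\item[(i)] If $u(0)\in H^3$, then for $r\ge1$,
\begin{gather*}
\|u\|_{L^2_tL^\infty_x}\les M^\kappa,\qquad
\|Au\|_{L^2_tL^\infty_x}\les M^\kappa\big(1+\|u\|_{L^\infty_tH^{2+\theta}}\big),\\
\|u\|_{L^\infty_tH^3}\les M^\kappa\big(1+\|u\|_{L^r_tH^3}\big).
\end{gather*}
\item[(ii)] The solution in $C_tH^1$ is a Lipschitz function of the data near $(u(0),B)$, with a radius and a constant depending only on $M$. If $N=\infty$, the truncated solutions whose data converge to $u(0)$ in $H^1$ converge to $u$ in $C_tH^1$.
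\end{itemize}
\end{lemma}

\begin{proof}
The $L^{10/3}([0,1]\times\T^3)$ Strichartz estimate of Bourgain and Demeter \cite{BD} loses an arbitrarily small number of derivatives. With Sobolev's inequality, it gives
\[
\|e^{it\Delta}g\|_{L^{10/3}([0,1];L^\infty)}\les\|g\|_{H^\theta}.
\]
For $d<3$, apply this to functions of fewer variables. The function $v=u-P_NB$ solves
\[
\partial_tv-i\Delta v=-i\lambda P_NF(u)-\gamma u+i\Delta P_NB,
\]
and $\|F(u)\|_{H^k}\les\|u\|_{L^\infty}^2\|u\|_{H^k}$. Hence, for an interval $J\subset[0,1]$, $t_0\in J$, and $\theta\le k\le4$,
\begin{align*}
&\|u\|_{L^\infty_JH^k}+\|A^{\frac{k-\theta}2}u\|_{L^{10/3}_JL^\infty}\\
&\qquad\les\|u(t_0)\|_{H^k}+M+\big(|J|+|J|^{2/5}\|u\|_{L^{10/3}_JL^\infty}^2\big)\|u\|_{L^\infty_JH^k}.
\end{align*}
Take $k=\theta$. A continuity argument gives $\|u\|_{L^{10/3}_JL^\infty}\les M$ when $|J|\le cM^{-5}$. For small $c$, the last term can then be absorbed for every $k$. Cover $[0,1]$ by $O(M^5)$ intervals of length $cM^{-5}$. Part (i) follows by taking $k=2+\theta$, and then $k=3$ with $t_0$ minimizing $\|u(t_0)\|_{H^3}$ on $J$.

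For differences, with $a=\|u\|_{L^\infty}+\|\tilde u\|_{L^\infty}$, we have
\[
\|F(u)-F(\tilde u)\|_{H^1}\les a^2\|u-\tilde u\|_{H^1}+a\|u-\tilde u\|_{L^\infty}\|u\|_{H^1}.
\]
The same linear estimates then give a contraction and Lipschitz dependence on each such interval. The convergence in (ii) follows because $(1-P_N)F(u)\to0$ in $L^1_tH^1$ and $P_NB\to B$ in $C_tH^6$.
\end{proof}

For $N<\infty$, we equip $\mathcal H_N$ with the scalar product $u\cdot v=(A^su,v)$. The symbols $D$, $\dv$, $\delta$, and the length $|b|$ of a vector field refer to this product. Then $\mu=(P_N)_*\mu_s$ is the standard Gaussian measure, $\dv X=0$, and the generator of \eqref{Gal} is
\[
\LL=\gamma\NN+X,\qquad \NN=\dv D-u\cdot D .
\]

We have $XH=0$, $\NN H\le-2H+C(1+H^{1/2})$, and $|DH|^2\les1+H^{3/2}$. Therefore
\begin{equation}\label{Lyap}
\LL H^q\le-c_qH^q+C_q\qquad\text{for all integers }q\ge1.
\end{equation}
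The Burkholder--Davis--Gundy inequality then bounds the moments of $\sup_{[0,T]}H(u)$, uniformly in $N$. With Lemma~\ref{LEM:loc} and Fatou's lemma, this proves Proposition~\ref{PROP:GWP} and shows that $\sup_t\E H(u(t))<\infty$.

By \eqref{Lyap}, the equation \eqref{Gal} has a stationary measure $\nu_N$, under which all moments of $H$ are bounded uniformly in $N$. By ellipticity, $\nu_N=f_N\mu$ with $f_N$ smooth and positive. Also, $\int\LL G\,d\nu_N=0$ for every polynomial $G$.

The next two lemmas are our nonlinear estimates.

\begin{lemma}\label{LEM:nf}
For each $\sigma\ge3$, there is a real homogeneous quartic polynomial $R_\sigma$ on $\mathcal H_N$ with the following properties. Set $\Sigma_\sigma=X(\frac12\|u\|_{H^\sigma}^2+R_\sigma)$, $R=R_s$, and $\Sigma=\Sigma_s$.
\begin{itemize}
\item[(i)] $|R_\sigma|+|\Sigma_\sigma|\les\|u\|_{H^{\sigma-1}}^2\|u\|_{H^4}(1+\|u\|_{H^2})^3$.
\item[(ii)] Each of $R$, $\Sigma$, and $\NN R$ has the form $\delta(b)+r$, where $b$ and $r$ are polynomials of degree at most $6$ and
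\[
|b|+|r|\les(1+\|u\|_{H^{s-2}})^6 .
\]
\item[(iii)] For all $L,p>0$, we have $\int_{\{\|u\|_{H^4}\le L\}}e^{p|R|}d\mu\le C(L,p)$.
\end{itemize}
\end{lemma}

\begin{lemma}\label{LEM:mom}
For every $q\ge1$, we have $\sup_N\int\|u\|_{H^{s-2}}^q\,d\nu_N<\infty$.
\end{lemma}

The theorem reduces to the following two propositions, of which the first rests on these lemmas.

\begin{proposition}\label{PROP:dens}
We have $\sup_N\int f_N\log f_N\,d\mu<\infty$. For every $L>0$, there are constants $c_N\in\R$ such that
\[
\sup_N\int_{\{\|u\|_{H^4}\le L\}}|\log f_N-c_N|\,d\mu<\infty .
\]
\end{proposition}

\begin{proposition}\label{PROP:erg}
Let $\nu_0$ be an ergodic stationary measure for \eqref{SNLS} with $\int\|u\|_{H^4}^8\,d\nu_0<\infty$. Then Theorem~\ref{THM:main}\,(ii) holds with $\nu_0$ in place of $\nu$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{THM:main}]
By Lemma~\ref{LEM:mom}, a subsequence of $\nu_N$ converges weakly on $H^1$ to a measure $\nu$ having all moments of $\|u\|_{H^{s-2}}$. By Lemma~\ref{LEM:loc}\,(ii) and Skorokhod's representation, $\nu$ is stationary for \eqref{SNLS}. Almost every ergodic component $\nu_0$ of $\nu$ satisfies the hypothesis of Proposition~\ref{PROP:erg}. Fix one. Integrating the conclusion of that proposition against any stationary measure shows that this measure equals $\nu_0$. This proves uniqueness and (ii).

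Now regard $f_N$ as the function $f_N(P_Nu)$ in $L^1(\mu_s)$. The entropy bound makes these functions uniformly integrable. Hence a further subsequence converges weakly in $L^1(\mu_s)$ to some $f$ with finite entropy. Testing against cylindrical functions gives $\nu=f\mu_s$.

Let $\mathcal B=\{\|u\|_{H^4}\le L\}$, with $L$ so large that $\nu(\mathcal B)>0$. Suppose that $c_N\to-\infty$ along a subsequence. Then $f_N\to0$ in measure on $\mathcal B$, and uniform integrability gives $\nu(\mathcal B)=0$, a contradiction. Thus $c_N$ is bounded below, and $\int_{\mathcal B}\max(-\log f_N,0)\,d\mu_s$ is bounded. This functional is convex and lower semicontinuous on $L^1$, so it is finite at the weak limit $f$. Hence $f>0$ almost everywhere on $\mathcal B$. Letting $L\to\infty$ proves (i).
\end{proof}

\subsection{Nonlinear estimate: Part 1}\label{SUB:nf}

In this subsection we prove Lemma~\ref{LEM:nf}. Write $u_n^+=u_n$ and $u_n^-=\bar u_n$. For $k\in\{4,6\}$ and fixed signs $\iota_j$, we consider forms
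\[
G(u)=\Re\sum_{\iota_1n_1+\dots+\iota_kn_k=0}c(n_1,\dots,n_k)\prod_{j=1}^ku_{n_j}^{\iota_j}.
\]
Let $n_1^*\ge n_2^*\ge n_3^*$ be the three largest of the $\jb{n_j}$, so that $n_1^*\sim n_2^*$. We use two classes of forms.
\begin{itemize}
\item $G$ is \emph{regular} if $|c|\les(n_1^*)^{2\sigma-4}(n_3^*)^4$.
\item $G$ is \emph{unpaired} if $|c|\les(n_1^*)^{2\sigma-2}(n_3^*)^2$ and, on the support of $c$, the following two conditions hold: $\jb{n_1},\jb{n_2}>\jb{n_j}$ for all $j\ge3$, and either $n_1\ne n_2$ or $\iota_1=\iota_2$.
\end{itemize}
We apply Young's inequality with the two highest frequencies in $\ell^2$ and the others in $\ell^1$. Since $\|u_n\|_{\ell^1}\les\|u\|_{H^2}$, forms of both classes obey the bound in Lemma~\ref{LEM:nf}\,(i).

Suppose now that $\sigma=s$. A regular form satisfies
\[
|G|\les\|u\|_{H^{s-2}}^2\|u\|_{H^6}^{k-2}\le\|u\|_{H^{s-2}}^k .
\]
An unpaired form can be written as $G=\Re\sum_nu_n^{\iota_1}p_n(u)$, where the polynomial $p_n$ does not contain the variable $u_n^{-\iota_1}$. Define $b_n=a_n^{-s}\bar p_n$ if $\iota_1=+$, and $b_n=a_n^{-s}p_n$ otherwise. Then $\partial b_n/\partial u_n=0$, so $\dv b=0$. Therefore
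\[
G=u\cdot b=\delta(b),\qquad |b|=\|\jb n^{-s}p_n\|_{\ell^2}\les\|u\|_{H^{s-2}}\|u\|_{H^4}^{k-2}.
\]
For (i), and for the claims on $R$ and $\Sigma$ in (ii), it thus suffices to write $R_\sigma$ and $\Sigma_\sigma$ as finite sums of regular and unpaired forms.

Every form below has a distinguished factor $\bar u_n$. We call a frequency configuration \emph{separated} if $\jb n\ge100\,n_3^*$. In that case exactly one other frequency is larger than $n_3^*$, and its length differs from $|n|$ by at most $4n_3^*$.

\begin{proof}[Proof of Lemma \ref{LEM:nf}]
\textbf{Removal of the gauge part.} Let $\eta(n,n')=1$ if $\frac12\le\jb n/\jb{n'}\le2$, and $\eta(n,n')=0$ otherwise. Recall that $V=|u|^2$ and $U=u^2$. We have
\begin{align*}
Q_\sigma:=X\big(\tfrac12\|u\|_{H^\sigma}^2\big)&=\lambda\Im\sum_na_n^\sigma F(u)_n\bar u_n\\
&=\lambda\Im\sum_{n,n'}\eta\,a_n^\sigma\big(2V_{n-n'}u_{n'}+U_{n+n'}\bar u_{n'}\big)\bar u_n+G_0 .
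\end{align*}
The coefficients of $G_0$ vanish on separated configurations and are $O((n_3^*)^{2\sigma})$ on the others. Hence $G_0$ is regular.

In the term containing $V$, write $2a_n^\sigma=(a_n^\sigma+a_{n'}^\sigma)+(a_n^\sigma-a_{n'}^\sigma)$. The matrix
\[
T=\big(\eta\,(a_n^\sigma+a_{n'}^\sigma)V_{n-n'}\big)_{n,n'}
\]
is Hermitian. It corresponds to the gauge transformation $e^{-i\lambda tA^{-\sigma}T}$, which for frozen $V$ is unitary on $H^\sigma$. Its contribution $\lambda\Im\sum T_{nn'}u_{n'}\bar u_n$ is zero. Symmetrizing the term containing $U$, we obtain
\begin{equation}\label{Q}
\begin{aligned}
Q_\sigma={}&\lambda\Im\sum\eta\,(a_n^\sigma-a_{n'}^\sigma)V_{n-n'}u_{n'}\bar u_n\\
&+\frac\lambda2\Im\sum\eta\,(a_n^\sigma+a_{n'}^\sigma)U_{n+n'}\bar u_{n'}\bar u_n+G_0 .
\end{aligned}
\end{equation}

\smallskip\noindent
\textbf{Normal form reduction.} Set
\[
\beta_1(n,n')=\eta\,\frac{a_n^\sigma-a_{n'}^\sigma}{a_n-a_{n'}},\qquad
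\beta_2(n,n')=\eta\,\frac{a_n^\sigma+a_{n'}^\sigma}{a_n+a_{n'}},
\]
with $\beta_1=0$ when $a_n=a_{n'}$. Both kernels are real, symmetric, and $O(\jb n^{2\sigma-2})$. Define
\[
T_1(V;v,u)=\sum\beta_1V_{n-n'}v_{n'}\bar u_n,\qquad
T_2(U;v,u)=\sum\beta_2U_{n+n'}\bar v_{n'}\bar u_n,
\]
and
\[
R_\sigma=\lambda\Re T_1(V;u,u)+\frac\lambda2\Re T_2(U;u,u).
\]
This function is invariant under $u\mapsto e^{i\alpha}u$, so we may differentiate it along $X^\circ$. The linear part $-iAu$ multiplies $u_{n'}\bar u_n$ by $i(a_n-a_{n'})$ and $\bar u_{n'}\bar u_n$ by $i(a_n+a_{n'})$. The resulting terms cancel the two sums in \eqref{Q}. With $Z=-i\lambda P_NF(u)$, we are left with
\begin{equation}\label{Sig}
\begin{aligned}
\Sigma_\sigma=G_0&+\lambda\Re T_1(X^\circ V;u,u)+\tfrac\lambda2\Re T_2(X^\circ U;u,u)\\
&+2\lambda\Re T_1(V;Z,u)+\lambda\Re T_2(U;Z,u).
\end{aligned}
\end{equation}

On configurations that are not separated, all coefficients in $R_\sigma$ and $\Sigma_\sigma-G_0$ are $O((n_3^*)^{2\sigma-2}(n_1^*)^2)$. Since $\sigma\ge3$, these configurations give regular forms.

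Consider the separated configurations. In $R_\sigma$ and in the two terms after $G_0$ in \eqref{Sig}, the highest frequencies are $n$ and $n'$. The coefficients are $O(\jb n^{2\sigma-2}(n_3^*)^2)$, and $\beta_1(n,n)=0$. These forms are unpaired.

In the last two terms of \eqref{Sig}, expand
\[
F(u)_{n'}=\sum_{m_1-m_2+m_3=n'}u_{m_1}\bar u_{m_2}u_{m_3}.
\]
Since $\jb{n'}\ge\frac12\jb n$, the two highest frequencies are $n$ and one of the $m_j$. We again get unpaired forms, except when $n\in\{m_1,m_3\}$ in $T_1$, or $n=m_2$ in $T_2$. In these paired terms, separation means exactly that the other four frequencies $m$ satisfy $\jb m\le\jb n/100$. Let $V^{(n)}$ and $U^{(n)}$ be formed from the part of $u$ carried by such frequencies. The paired terms in $T_1(V;Z,u)$ and $T_2(U;Z,u)$ add up to
\[
-2i\lambda\sum_{|n|,|n'|\le N}\beta_1\big|V^{(n)}_{n-n'}\big|^2|u_n|^2
\qquad\text{and}\qquad
i\lambda\sum_{|n|,|n'|\le N}\beta_2\big|U^{(n)}_{n+n'}\big|^2|u_n|^2,
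\]
respectively. Both are purely imaginary and do not contribute to \eqref{Sig}. This proves (i), and (ii) for $R$ and $\Sigma$.

\smallskip\noindent
\textbf{Remaining claims.} Let $\sigma=s$. We have $\NN R=\dv DR-4R$, with $\dv D=4\sum_ma_m^{-s}\partial_{u_m}\partial_{\bar u_m}$. Since $\beta_1(n,n)=0$, a nonzero contraction must pair a factor of $V$ or $U$ with the factor of frequency $n$ or $n'$. Hence
\[
|\dv DR|\les\sum_{n,n'}\eta\,\jb n^{2s-2}\jb{n'}^{-2s}|u_n|^2\les\|u\|_{H^1}^2 .
\]
This completes (ii).

For (iii), note that $|V_k|+|U_k|\les L^2\jb k^{-4}$ when $\|u\|_{H^4}\le L$. On this set,
\[
|R|\les L^2\sum_k\jb k^{-4}\big(|W_{k,1}|+|W_{k,2}|\big),
\]
where
\[
W_{k,1}=\sum_{n-n'=k}\beta_1u_{n'}\bar u_n,\qquad W_{k,2}=\sum_{n+n'=k}\beta_2\bar u_{n'}\bar u_n .
\]
The terms with $|n|\le K$ contribute at most $C(K,L)$ to $W_{k,j}$. Let $W_{k,j}^{>}$ be the sum of the other terms. Distinct monomials in this sum are orthogonal in $L^2(\mu)$, so
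\[
\|W^{>}_{k,j}\|_{L^2(\mu)}^2\les\sum_{|n|>K}\jb n^{-4}\les K^{-1}.
\]
Proposition~\ref{PROP:G}\,(iv) gives $\int\exp(cK^{1/2}|W^>_{k,j}|)\,d\mu\le2$, uniformly in $k$. Choose $K$ large in terms of $L$ and $p$. Jensen's inequality with the summable weights $\jb k^{-4}$ then proves (iii).
\end{proof}

\subsection{Nonlinear estimate: Part 2}

In this subsection we prove Lemma~\ref{LEM:mom}. We pass from $H^1$ to $H^3$, and then from $H^3$ to $H^{s-2}$.

\begin{proof}[Proof of Lemma \ref{LEM:mom}]
\textbf{A general inequality.} Let $\sigma_0<\sigma\le s-2$, and put $m=1+\|u\|_{H^{\sigma_0}}$ and $y=1+\|u\|_{H^\sigma}$. Assume that all moments of $m$ under $\nu_N$ are bounded uniformly in $N$. Let $E=\frac12\|u\|_{H^\sigma}^2+G$, where $G$ is a polynomial of degree at most $8$ with
\begin{equation}\label{sub}
|G|\les m^\kappa y^{2-\epsilon}\qquad\text{for some }0<\epsilon\le1.
\end{equation}
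We claim that, for every integer $q\ge2$,
\begin{equation}\label{gen}
\int y^{2q}\,d\nu_N\les1+\int m^\kappa y^{2q-2}|XE|\,d\nu_N .
\end{equation}

The functions $t\mapsto G(tu)$ and $t\mapsto G(u+th)$, with $\|h\|_{H^\sigma}\le1$, are polynomials of bounded degree. Their derivatives on $[-1,1]$ therefore satisfy the bound \eqref{sub}. An orthonormal basis $(h_j)$ of $H^s$ satisfies $\sum\|h_j\|_{H^\sigma}^2<\infty$, since $d\le3$. Consequently
\[
|\NN E+2E|+|DE|\les m^\kappa y^{2-\epsilon}.
\]
Also, $E^q=2^{-q}y^{2q}+O(m^\kappa y^{2q-\epsilon})$. It follows that
\[
\LL E^q=qE^{q-1}XE-2^{1-q}\gamma q\,y^{2q}+O(m^\kappa y^{2q-\epsilon}).
\]
Integrating against $\nu_N$ and using Young's inequality gives \eqref{gen}. All the integrals here are finite for fixed $N$.

\smallskip\noindent
$\bullet$ \textbf{Case (i): $\sigma_0=1$ and $\sigma=3$.} In the spirit of \cite{PTV}, we use an energy built from the time derivative:
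\[
E=\tfrac12H''(u)[X^\circ,X^\circ]=\tfrac12\|X^\circ\|_{H^1}^2+\tfrac\lambda2\big(F'(u)X^\circ,X^\circ\big).
\]
Sobolev's inequality and $\|u\|_{H^2}^2\le my$ give
\[
\|F(u)\|_{L^2}\les m^3,\qquad\|F(u)\|_{H^1}\les m^3y^{1/2},
\]
and
\[
\int|u|^2|X^\circ|^2dx\les m^2\|X^\circ\|_{L^2}\|X^\circ\|_{H^1}\les m^\kappa y^{3/2}.
\]
Thus \eqref{sub} holds with $\epsilon=\frac12$.

Along $\dot u=X^\circ(u)$, we have $\ddot u=-iP_NH''(u)\dot u$, and hence $H''(u)[\ddot u,\dot u]=0$. Therefore $XE=\frac12H'''(u)[X^\circ,X^\circ,X^\circ]$. Using the embedding $H^{2/3}\subset L^{18/5}$, we find
\begin{align*}
|XE|&\les\int|u||Au|^3dx+\|u\|_{L^6}\|P_NF(u)\|_{L^{18/5}}^3\\
&\les my\,\|u\|_{L^\infty}\|Au\|_{L^\infty}+m^\kappa y .
\end{align*}

Let $u(t)$, $0\le t\le1$, be the stationary solution of \eqref{Gal} with law $\nu_N$. All moments of the variable $M$ of Lemma~\ref{LEM:loc} are bounded uniformly in $N$. We apply Lemma~\ref{LEM:loc}\,(i) with $r=2q$, together with $\|u\|_{H^{2+\theta}}\le m\,y^{39/40}$. This gives, for each realization,
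\[
\int_0^1m^\kappa y^{2q-2}|XE|\,dt\les M^\kappa\sup_{[0,1]}y^{2q-\frac1{40}}
\les M^\kappa\Big(\int_0^1y^{2q}dt\Big)^{1-\frac1{80q}}.
\]
Take expectations and use stationarity and Young's inequality. The last term of \eqref{gen} is then absorbed into the left side. Hence all moments of $\|u\|_{H^3}$ are bounded uniformly in $N$.

\smallskip\noindent
$\bullet$ \textbf{Case (ii): $\sigma_0=3$ and $\sigma=s-2$.} Take $G=R_\sigma$. Lemma~\ref{LEM:nf}\,(i) and interpolation between $H^3$ and $H^\sigma$ give
\[
|G|+|XE|\les m^\kappa y^{2-\frac1{\sigma-3}}.
\]
The conclusion follows from \eqref{gen} and Young's inequality.
\end{proof}

\subsection{Estimates on the densities}

In this subsection we write $f=f_N$ and $Q=Q_s=\delta(X)$.

\begin{proof}[Proof of Proposition \ref{PROP:dens}]
\textbf{Entropy bound.} Apply Proposition~\ref{PROP:G}\,(i) with $b=\gamma^{-1}X-u$. Since $u$ is a gradient, $D\log f$ is the projection of $\gamma^{-1}X$ onto the gradients in $L^2(\nu_N)$. Thus $\mathcal I=\int|D\log f|^2d\nu_N$ is finite, and
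\[
\gamma\mathcal I=\int X\cdot Df\,d\mu=\int Q\,d\nu_N
=\int(Q+\LL R)\,d\nu_N=\int(\Sigma+\gamma\NN R)\,d\nu_N .
\]
The third equality uses stationarity. The integrations by parts here and below are justified by the finiteness of $\mathcal I$ and of all moments.

By Lemma~\ref{LEM:nf}\,(ii), we may write $\Sigma+\gamma\NN R=\delta(b)+r$. Then Lemma~\ref{LEM:mom} gives
\[
\gamma\mathcal I=\int(b\cdot D\log f+r)\,d\nu_N
\le\mathcal I^{1/2}\|b\|_{L^2(\nu_N)}+\|r\|_{L^1(\nu_N)}\les\mathcal I^{1/2}+1 .
\]
Hence $\mathcal I\les1$, and Proposition~\ref{PROP:G}\,(ii) bounds the entropy.

\smallskip\noindent
\textbf{Logarithmic bound.} We adapt Moser's estimate on the logarithm of a positive solution. Constants may now depend on $L$. The stationary equation is $\gamma\NN f-Xf+Qf=0$. Divide by $f$ and set $\ell=\log f+R$. This gives
\begin{equation}\label{log}
\gamma|D\log f|^2=-\gamma\NN\log f+X\ell-\Sigma .
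\end{equation}
Let $w=\big(1-(2L)^{-2}\|u\|_{H^4}^2\big)_+^{20}$. This function is log-concave and compactly supported, and it satisfies $|Dw|+|Xw|\les w^{19/20}$.

Since $d\le3$, the measure $\mu_s$ has all moments of $\|u\|_{H^{s-2}}$. By Lemma~\ref{LEM:nf}\,(ii), (iii) and Proposition~\ref{PROP:G}\,(iv), the functions
\begin{equation}\label{list}
\Sigma,\quad R,\quad|DR|,\quad e^{|R|},\quad|Dw|/w,\quad Xw/w
\end{equation}
are therefore bounded in $L^{20}(w\mu)$, uniformly in $N$.

Put $\rho=we^{-R}\mu$ and $\mathcal J=\int|D\log f|^2d\rho$. Integrate \eqref{log} against $\rho$ and integrate by parts. For every constant $c$, we get
\[
\gamma\mathcal J=\gamma\int D\log f\cdot\Big(\frac{Dw}w-DR\Big)d\rho
+\int(\ell-c)\Big(\Sigma-\frac{Xw}w\Big)d\rho-\int\Sigma\,d\rho .
\]
By \eqref{list} and H\"older's inequality,
\[
\mathcal J\les\mathcal J^{1/2}+\|\ell-c\|_{L^{3/2}(w\mu)}+1 .
\]
On the other hand, Proposition~\ref{PROP:G}\,(iii) provides $c=c_N$ such that
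\[
\|\ell-c_N\|_{L^{3/2}(w\mu)}\les\mathcal J^{1/2}\|e^{R/2}\|_{L^6(w\mu)}+\|DR\|_{L^{3/2}(w\mu)}\les\mathcal J^{1/2}+1 .
\]
Thus $\mathcal J\les1$, and $\log f-c_N$ is bounded in $L^{3/2}(w\mu)$. Since $w\ge(3/4)^{20}$ on $\{\|u\|_{H^4}\le L\}$, the proof is complete.
\end{proof}

\subsection{Asymptotic coupling}

We now take $N=\infty$. We follow the coupling scheme of \cite{HMS,GMR}, with a relative energy in the spirit of \cite{DO}. The useful point is that only the reference solution needs to be smooth, and it is supplied by $\nu_0$.

\begin{proof}[Proof of Proposition \ref{PROP:erg}]
Fix $\varphi$, and let $\mathcal A$ be the set of trajectories along which the time averages of $\varphi$ converge to $\int\varphi\,d\nu_0$. Let $h(u_0)$ be the probability of $\mathcal A$ for the solution starting at $u_0$. We must show that $h\equiv1$.

\smallskip\noindent
\textbf{Relative energy.} For $u\in H^4$ and $v\in H^1$, set
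\begin{align*}
\EE(u,v)&=H(u+v)-H(u)-H'(u)v\\
&=\frac12\|v\|_{H^1}^2+\lambda\int\Big(\frac12|u|^2|v|^2+\frac14\big(2\Re(\bar uv)+|v|^2\big)^2\Big)dx .
\end{align*}
Its $L^2$-gradient in $v$ is $\EE_v=Av+\lambda(F(u+v)-F(u))$. Convexity in $v$ gives $(\EE_v,v)\ge\EE$.

Let $u$ solve \eqref{SNLS} with data in $H^4$. For $K\ge2$, let $\tilde u=u+v$ solve \eqref{SNLS} with the same noise and with the additional drift $-KP_Kv$. This bounded linear term does not affect the local theory. We have
\[
\partial_tv=-i\EE_v+iv-\gamma v-KP_Kv .
\]
The function $\EE$ is invariant under simultaneous rotation of $u$ and $v$, so the term $iv$ cancels the term $iu$ in $X$. It\^o's formula gives
\begin{equation}\label{Ito}
\begin{aligned}
d\EE={}&\Big[-\gamma(\EE_v,v)-K(\EE_v,P_Kv)+\EE_u[X^\circ(u)-\gamma u]\\
&\qquad+\gamma\sum_j\EE_{uu}[h_j,h_j]\Big]dt+\EE_u[dB],
\end{aligned}
\end{equation}
where $(h_j)$ is the real Fourier basis of $H^s$. Every term is continuous in $v\in H^1$, so \eqref{Ito} is justified by approximating $v(0)$ with smooth functions.

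Let $Y=(1+\|u\|_{H^4})^4$, and suppose that $\EE\le K^{-2}$. The integrands of $\EE_u$ and $\EE_{uu}$ are $O(|u||v|^2+|v|^3)$ and $O(|v|^2)$, respectively. Moreover, $\|v\|_{L^3}^3\les\|v\|_{L^2}\EE$. Hence the third and fourth drift terms are bounded by
\[
CY\EE^{1/2}\|v\|_{L^2}\le CY\EE^{1/2}\big(\|P_Kv\|_{L^2}+K^{-1}\EE^{1/2}\big).
\]
For the second term, use $(F'(u)P_Kv,P_Kv)\ge0$ together with
\begin{align*}
&\|F(u+v)-F(u)-F'(u)P_Kv\|_{L^2}\\
&\qquad\les Y\big(\|(1-P_K)v\|_{L^2}+\|v\|_{H^1}^2\big)\les YK^{-1}\EE^{1/2}.
\end{align*}
This gives
\[
-K(\EE_v,P_Kv)\le-K\|P_Kv\|_{L^2}^2+CY\EE^{1/2}\|P_Kv\|_{L^2}.
\]
Altogether, the drift in \eqref{Ito} is at most
\begin{equation}\label{drift}
\big(-\gamma+C_1K^{-1}Y^2\big)\EE,
\end{equation}
where $C_1$ does not depend on $K$.

\smallskip\noindent
\textbf{A lower bound for $h$ on one ball.} Fix $K$ so that $C_1K^{-1}\int Y^2d\nu_0<\gamma/2$. By Birkhoff's theorem, there is $u_*\in H^4$ such that the solution $u$ starting at $u_*$ almost surely belongs to $\mathcal A$ and satisfies
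\[
\Gamma:=\sup_{t\ge0}\int_0^t\Big(C_1K^{-1}Y^2-\frac\gamma2\Big)dt'<\infty .
\]
Choose $\Gamma_0\ge0$ with $\PP(\Gamma\le\Gamma_0)\ge\frac34$. Let $\mathcal O$ be an $H^1$-ball around $u_*$ on which
\[
\EE(u_*,u_0-u_*)\le\tfrac18K^{-2}e^{-\Gamma_0}.
\]
For $u_0\in\mathcal O$, start $\tilde u$ at $u_0$, and switch off the additional drift at the time
\[
\tau=\inf\{t:\EE(t)\ge K^{-2}e^{-\gamma t/2}\}.
\]
Then $\tilde u$ is global. By \eqref{drift}, the process
\[
S(t)=\EE(t\wedge\tau)\exp\Big(\int_0^{t\wedge\tau}(\gamma-C_1K^{-1}Y^2)\,dt'\Big)
\]
is a nonnegative supermartingale. The maximal inequality gives $\sup S<\frac12K^{-2}e^{-\Gamma_0}$ with probability at least $\frac34$. For $t\le\tau$, we have $\EE(t)\le S(t)e^{\Gamma-\gamma t/2}$. Thus $\tau=\infty$ with probability at least $\frac12$. On this event $\|v(t)\|_{H^1}\to0$, and so $\tilde u\in\mathcal A$.

The process $\tilde u$ solves \eqref{SNLS} with $W$ replaced by $W+\int_0^tg\,dt'$, where
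\[
g=-(2\gamma)^{-1/2}KA^{s/2}P_Kv\,\mathbf 1_{t<\tau}.
\]
By the definition of $\tau$, the integral $\int_0^\infty\|g\|_{L^2}^2dt$ is bounded by a deterministic constant $C_2$. Girsanov's theorem and the Cauchy--Schwarz inequality now yield
\[
\tfrac12\le\PP(\tilde u\in\mathcal A)\le e^{C_2/2}h(u_0)^{1/2}.
\]
Hence $\inf_{\mathcal O}h>0$.

\smallskip\noindent
\textbf{Conclusion.} Choose a smooth $u_1\in\mathcal O$. The path $t\mapsto tu_1$, $0\le t\le1$, solves \eqref{Gal} with $N=\infty$ and a suitable smooth $B$. The law of the Wiener process $B$ has full support among the continuous $H^6$-valued paths starting at zero. By Lemma~\ref{LEM:loc}\,(ii), there is therefore a ball $\mathcal O_0$ around $0$ on which $\mathcal P_1(\cdot,\mathcal O)$ is bounded below by a positive constant.

When $B=0$, we have $H(u(t))\le e^{-2\gamma t}H(u_0)$. By Lemma~\ref{LEM:loc}\,(ii) again, for every bounded set in $H^1$ there is a time $t$ such that $\mathcal P_t(\cdot,\mathcal O_0)$ is bounded below on that set by a positive constant.

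Since $\mathcal A$ is invariant under time shifts, $h=\mathcal P_th$. Thus $h$ has a positive lower bound on each bounded subset of $H^1$. Now fix any initial datum. The bound $\sup_t\E H(u(t))<\infty$ and Fatou's lemma give $\liminf_{k\to\infty}\|u(k)\|_{H^1}<\infty$ almost surely, where $k$ runs over the integers. Hence $\limsup_kh(u(k))>0$ almost surely. By L\'evy's zero--one law, $h(u(k))\to\mathbf 1_{\mathcal A}(u)$. Therefore $u\in\mathcal A$ almost surely.
\end{proof}

\end{document}
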